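# Connected ε-Envy-Free Cake Cutting Needs Θ(n/ε) Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** A connected ε-envy-free division of a cake among $n$ additive agents can be found with $O(n/\varepsilon)$ Robertson–Webb queries, by asking each agent for $O(1/\varepsilon)$ quantiles. We prove that this is optimal in both parameters, even for randomized protocols, once $n$ and $1/\varepsilon$ exceed absolute constants. The best previous lower bound for fixed $n$ was $\Omega_n(\varepsilon^{-1/3})$. We also show that ε-consensus halving has query complexity $\Theta(1/\varepsilon)$ for every sufficiently large fixed number of additive agents.

## 1. Introduction

The cake is $[0,1]$. Agent $i$ has a nonatomic probability measure $V_i$ with cumulative function $F_i$. An *evaluation query* returns $F_i(x)$. A *cut query* returns the leftmost $x$ with $F_i(x)=\alpha$. Queries about general intervals reduce to two such queries. Query points and output cuts may be arbitrary reals.

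A *connected allocation* partitions the cake into intervals $A_1,\dots,A_n$, one per agent. It is *ε-envy-free* if $V_i(A_i)\ge V_i(A_j)-\varepsilon$ for all $i,j$. An *ε-consensus halving* is a step function $\chi:[0,1]\to\{\pm1\}$ with at most $n$ sign changes and $|\int\chi\,dV_i|\le\varepsilon$ for all $i$.

A randomized protocol must succeed with probability at least $2/3$ on every instance. Its cost is its worst-case expected number of queries.

### Previous results

Exact connected envy-free allocations exist [14], but no finite protocol finds one when $n\ge3$ [15]. For the approximate problem, Brânzei and Nisan [3] proved an upper bound of $O(n/\varepsilon)$ and a deterministic lower bound of $\Omega(\log(1/\varepsilon))$. They conjectured that four agents already need $\Omega(1/\varepsilon)$ queries.

Hollender and Rubinstein [10] refuted this with a polylogarithmic protocol for four agents. Mackenzie and Suzuki [13] gave one for five agents (see also [16]). Building on [9] and [12], they also proved the best known lower bound: $\Omega_n(\varepsilon^{-1/3})$ randomized queries for every fixed $n\ge7$. Kawase, Roy and Sanpui [12] proved PPAD-completeness when $n$ is part of the input.

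For consensus halving, $O(n^2/\varepsilon)$ queries suffice [3]. Deligkas, Filos-Ratsikas and Hollender [6] proved polynomial lower bounds for non-additive valuations. They asked for the query complexity with a constant number of additive agents.

### New results

**Theorem 1.** There are absolute constants $n_0,\varepsilon_0,c>0$ such that, for all $n\ge n_0$ and $0<\varepsilon\le\varepsilon_0$, every randomized protocol for connected ε-envy-free division has cost at least $cn/\varepsilon$. This holds even for piecewise constant densities. In this range the deterministic and randomized query complexities are both $\Theta(n/\varepsilon)$.

**Theorem 2.** The same lower bound holds for ε-consensus halving. Its query complexity is therefore $\Theta(1/\varepsilon)$ for every fixed $n\ge n_0$.

So the rate conjectured by Brânzei and Nisan is correct for all but finitely many $n$. Our $n_0$ is very large and is not optimized. We prove nothing new for $n<n_0$.

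We recall the upper bound in Theorem 1. Ask each agent for her quantiles at multiples of $1/\lceil4/\varepsilon\rceil$ and interpolate linearly. This approximates each $F_i$ within $\varepsilon/4$, so an exact solution for the interpolants is ε-envy-free.

### The idea and its sources

Brânzei and Phillips [4] prove an $\Omega(1/\varepsilon)$ bound for approximate Stackelberg allocations by hiding a *spike*. They raise a density on the left half of a short interval and lower it equally on the right half. A query learns nothing about the spike unless it lands inside it.

One spike suffices for their optimization problem. It does not suffice for envy-freeness, because a solution of the unspiked instance remains a solution unless one of its cuts meets the spike. We instead use $\Theta(1/\varepsilon)$ spikes to store a flow on an expander, and we make every solution reveal the sink of that flow.

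- Section 2 shows that finding the sink takes linearly many probes.
- Sections 3 and 4 encode this search in a constant number of equations, losing only a constant factor in precision. This is possible because the Margulis expander has Lipschitz coordinates.
- Sections 5 and 6 realize the equations by envy constraints that remain hard when outsiders take both ends of the cake. This lets us place $\Omega(n)$ independent instances side by side.

The cyclic price argument and the arrangement of slots in Section 6 are adapted from [12]. They were used for fixed $n$ in [13] and have an antecedent in [15]. The planar encoding follows the approach of [8, 5]. Section 2 combines a closure operation familiar from proof complexity [2] with double counting in the style of the relational adversary method [1].

## 2. Finding the sink of a flow

Let $M\ge25$ and $N=M^2$. A *constant* is always independent of $M$ and of the hidden input.

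We use the following theorem of Gabber and Galil [7], as stated in [11, Theorem 8.2]. Consider the 8-regular multigraph on $\mathbb Z_M^2$ given by the eight permutations
$$(p,q)\mapsto(p\pm2q,\,q),\quad(p\pm(2q+1),\,q),\quad(p,\,q\pm2p),\quad(p,\,q\pm(2p+1)).$$
All its nontrivial adjacency eigenvalues have absolute value at most $5\sqrt2$.

Let $T_1,\dots,T_r$, with $r=8^{40}$, be all compositions of 40 of these maps. Each $T_k$ and each $T_k^{-1}$ is affine modulo $M$ with constant integer coefficients. Form a directed multigraph with an arc $(v,k)$ from $v$ to $T_kv$ for every $v$ and $k$.

Since $(5\sqrt2/8)^{40}<1/100$, a vertex set $S$ spans at most $r(|S|^2/N+|S|/100)$ arcs, including loops. Put $\kappa=r/50$. Then
$$|S|\le N/100\quad\Longrightarrow\quad S\text{ spans at most }\kappa|S|\text{ arcs}.\tag{1}$$

Number the vertices $1,\dots,N$ in snake order. That is, if $x-1=pM+j$ with $0\le j<M$, then vertex $x$ is $(P(x),Q(x))$, where $P(x)=p$, and $Q(x)$ is $j$ for even $p$ and $M-1-j$ for odd $p$. Both $P$ and $Q$ are 1-Lipschitz.

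Let $\mathcal F$ be the set of functions $\varphi$ from arcs to $\{0,1\}$ such that, for some vertex $t$,
$$\mathrm{out}_\varphi(v)-\mathrm{in}_\varphi(v)=\mathbf 1[v=N]-\mathbf 1[v=t]\qquad\text{for all }v.$$
The *sink* $t=t(\varphi)$ is determined by $\varphi$. We allow $t=N$, so $\mathcal F$ is nonempty. A *probe* at $v$ reveals $\varphi$ on all arcs incident with $v$.

**Lemma 3.** A deterministic algorithm making at most $N/400$ probes outputs $t(\varphi)$ for at most one tenth of all $\varphi\in\mathcal F$.

*Proof.* Make the algorithm probe its output. It now makes at most $q=\lfloor N/400\rfloor+1$ probes, and $2q+1\le N/100$.

We add further probes so that, between requests of the original algorithm, every unprobed vertex is joined to the probed set $S$ by fewer than $2\kappa$ arcs. Arcs in both directions are counted. When the algorithm requests $v\notin S$, start from $S\cup\{v\}$ and repeatedly add a vertex joined to the current set by at least $2\kappa$ arcs. Call these added vertices *forced*, and let $S'$ be the resulting set.

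At most $q$ vertices are forced during the whole run. Otherwise, when the $(q+1)$-st is added, the current set has at most $2q+1$ vertices and spans at least $2\kappa(q+1)$ arcs, contradicting (1).

Hence (1) applies to every nonempty subset of $S'\setminus S$. Each such subset therefore has a vertex incident with at most $2\kappa$ of the arcs it spans. Order $S'\setminus S$ by placing such a vertex last and recursing, and probe the vertices in this order.

Every run of the extended algorithm has the following property.

> $(*)$ For each vertex $u$, at most $4\kappa$ arcs join $u$ to itself or to vertices probed before $u$.

If $u$ is never probed, all probed vertices count as before $u$. In that case we use that $u$ has at most $\kappa$ loops, by (1).

Let $\mathcal F^*$ be the set of inputs on which the extended algorithm probes the sink. Fix $\varphi\in\mathcal F^*$ with sink $t$. Call an arc *free* if it leaves $t$ and carries 0, or enters $t$ and carries 1. There are $r-\mathrm{out}_\varphi(t)+\mathrm{in}_\varphi(t)\ge r$ free arcs. By $(*)$, at least $r-4\kappa$ of them join $t$ to a vertex $u\ne t$ that is not probed before $t$.

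Flipping the bit on such an arc $e$ gives $\varphi'\in\mathcal F$ with sink $u$. No probe before $t$ sees $e$, so the runs on $\varphi$ and $\varphi'$ make the same probes up to and including $t$. Thus, in the run on $\varphi'$, the arc $e$ joins the sink to a vertex probed before it. By $(*)$, each $\varphi'$ has at most $4\kappa$ such arcs.

The map $(\varphi,e)\mapsto(\varphi',e)$ is injective. Therefore $|\mathcal F^*|(r-4\kappa)\le4\kappa|\mathcal F|$, which gives $|\mathcal F^*|/|\mathcal F|\le2/23$. ∎

### From cake queries to probes

Call an object *public* if it does not depend on $\varphi$. It may depend on $M$.

A *spike* on an interval $J$ is a continuous function that vanishes outside $J$ and is linear on each half of $J$. Its height may be positive, negative or zero. A *spike train* is a locally finite sum of spikes on public intervals with disjoint interiors, where each height is determined by one probe at a public vertex.

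**Lemma 4.** Suppose an instance is built from $\varphi_1,\dots,\varphi_G\in\mathcal F$ so that:

1. Each agent's cumulative function is a public function plus a spike train for one fixed $\varphi_h$.
2. All the sinks $t(\varphi_h)$ can be computed from any correct output without probes.

Then every randomized protocol has cost at least $GN/800$.

*Proof.* Each query can be answered with at most one probe. This is clear for evaluation queries. For a cut query, the cumulative function is nondecreasing and is public outside the interiors of the spike intervals. So either the answer is public, or we know which spike interval contains it.

Choose the $\varphi_h$ independently and uniformly. If the protocol has cost $\Gamma$, some $\varphi_h$ receives at most $\Gamma/G$ probes in expectation. Abort the run before it exceeds $N/400$ probes to $\varphi_h$. By Markov's inequality, we still obtain $t(\varphi_h)$ with probability at least $2/3-400\Gamma/(GN)$.

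Lemma 3, applied for each fixing of the coins and the other flows, bounds this probability by $1/10$. Hence $\Gamma\ge GN/800$. ∎

## 3. A planar vector field

Divide $[0,N]^2$ into cells $C_{x,y}=[x-1,x]\times[y-1,y]$. For every arc $v\to w$ carrying 1, send one unit of flow from $C_{v,v}$ vertically to $C_{v,w}$, and then horizontally to $C_{w,w}$. Send one more unit into $C_{N,N}$ through its top side. Flow is then conserved at every cell except $C_{t,t}$.

The net upward flow across $[x-1,x]\times\{y\}$ and the net rightward flow across $\{x\}\times[y-1,y]$ are
$$\begin{aligned}
\mathrm{up}(x,y)&=\sum_k\varphi(x,k)\big(\mathbf 1[x\le y]-\mathbf 1[T_kx\le y]\big)-\mathbf 1[x=y=N],\\
\mathrm{rt}(x,y)&=\sum_k\varphi(T_k^{-1}y,k)\big(\mathbf 1[T_k^{-1}y\le x]-\mathbf 1[y\le x]\big).
\end{aligned}\tag{2}$$
Both are integers of absolute value at most $r$.

Identify $\mathbb R^2$ with $\mathbb C$ and write $\mathrm e(\theta)=e^{2\pi i\theta}$. On the grid lines define, for $0\le s\le1$,
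$$E(x-1+s,\,y)=\mathrm e\big(s\cdot\mathrm{up}(x,y)\big),\qquad E(x,\,y-1+s)=\mathrm e\big(-s\cdot\mathrm{rt}(x,y)\big).$$
The winding number of $E$ around a cell equals the net inflow of that cell.

For each of the finitely many quadruples of side flows, fix a continuous extension to the unit square, independently of $M$ and $\varphi$. When the winding number is zero, choose the extension to take values in the unit circle. This defines $E$ on $[0,N]^2$. Put
$$D(z)=E(z)\,\mathrm e\big(\tfrac12\max\{0,\,z_1-N+1\}\big).$$
For $z\in\mathbb R^2$, let $\hat z$ be the nearest point of $[0,N]^2$, and extend $D$ by $D(z)=D(\hat z)$.

**Lemma 5.** If $|z-\hat z-D(z)|<1$, then $t(\varphi)=\lceil\hat z_1\rceil$.

*Proof.* The field $D$ equals $1$ on the left side of the square and $-1$ on the right side. On the top and bottom it equals $1$, except in the last column. There it is $\mathrm e(s/2)$ on the bottom and $\mathrm e(-s/2)$ on the top.

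So $D$ never points outward, and $\langle z-\hat z,D(z)\rangle\le0$ for all $z$. Consequently $|D(\hat z)|\le|z-\hat z-D(z)|<1$. This is possible only if $\hat z$ is in the interior of $C_{t,t}$. ∎

## 4. A hard system of constantly many equations

A *network* with input $z\in\mathbb R^2$ is a list of gates $1,\dots,m$. Gate $s$ applies a piecewise linear function $f_s:\mathbb R\to\mathbb R$ to its argument, and each $f_s$ is either public or a spike train. Gates 1 and 2 have arguments $z_1,z_2$ and return $\hat z_1,\hat z_2$. Every later argument is an integer linear combination of earlier gate values. The outputs are also integer linear combinations of gate values.

**Lemma 6.** There is a network whose output $\Psi(z)\in\mathbb R^2$ satisfies
$$|\Psi(z)-\hat z-D(z)|\le1/4\qquad\text{for all }z.$$
Its size and integer coefficients are constants. For a constant integer $L$, every $f_s$ is $L$-Lipschitz and satisfies $|f_s|\le LN$. All its spike intervals lie in $[1/2,\,N+1/2]$.

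*Proof.* Constants, multiplication by a fixed real, and $\max(0,\cdot)$ are available as public gates. Hence networks can compute affine functions, maxima and minima.

*Step 1: integer points.* We first compute a vector $\tau(x,y)\in[-1,1]^d$, with $d$ constant, that is defined for all real $x,y$. At integer points of $[0,N]^2$ it will lie in $\{-1,0,1\}^d$ and determine the function
$$\zeta\mapsto D\big((x,y)+\zeta\big),\qquad\zeta\in[-1,1]^2,\tag{3}$$
by a rule independent of $M$ and $\varphi$.

The function (3) is determined by which of the four adjacent cells exist, which of them lie in the last column, and their side flows. By (2), it suffices to record the following for all $x'\in\{x-1,x,x+1\}$, all $y'\in\{y-1,y,y+1\}$ and all $k$:

- the signs of $x'$, $y'$, $N-x'$, $N-y'$ and $x'-y'$;
- the bits $\varphi(x',k)$ and $\varphi(T_k^{-1}y',k)$, where defined;
- data deciding whether $T_kx'\le y'$ and whether $T_k^{-1}y'\le x'$, when $x'$ and $y'$ are vertices.

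The sign of an integer is obtained by clipping it to $[-1,1]$. The bits are values of spike trains
$$u\mapsto\sum_{v=1}^N\beta_v\max\{0,\,1-2|u-v|\},$$
where $\beta_v$ is $\varphi(v,k)$ or $\varphi(T_k^{-1}v,k)$. A probe at $v$ reveals $\beta_v$.

For the comparisons, extend $P$, $Q$ and $P\bmod2$ by linear interpolation, constant outside $[1,N]$. These are public 1-Lipschitz gates. The vertex $T_kx'$ has coordinates $(A-iM,\,B-jM)$, where $A$ and $B$ are fixed integer affine forms in $P(x'),Q(x')$, and the integers $i,j$ are bounded by a constant. Record $P(y')\bmod2$ and, for all $i,j$ in a sufficiently large constant range, the signs of
$$A-iM,\qquad B-jM,\qquad A-iM-P(y'),\qquad B-jM-Q(y').$$
The first two families identify the correct $i$ and $j$. The remaining data then decide the comparison in snake order. The same works for $T_k^{-1}$. This constructs $\tau$.

By the Tietze extension theorem, there is a fixed continuous function $H$ on $[-1,1]^{d+2}$ such that $H(\tau(x,y),\zeta)=D((x,y)+\zeta)$ at all integer points $(x,y)$ of the square.

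*Step 2: interpolation.* For $\rho\in\{0,1,2\}$, let $R_\rho$ equal $j$ on $[j-1,j+1]$ for every integer $j\equiv\rho\pmod3$, and let it be linear in between. Let $w_\rho(u)=\max\{0,\,1-\mathrm{dist}(u,\rho+3\mathbb Z)\}$. These public functions are 3-Lipschitz. They satisfy $\sum_\rho w_\rho=1$ and $|u-R_\rho(u)|\le1$.

Put $c_{\rho\rho'}=(R_\rho(\hat z_1),R_{\rho'}(\hat z_2))$. If $w_\rho(\hat z_1)w_{\rho'}(\hat z_2)>0$, then $c_{\rho\rho'}$ is an integer point of the square. Hence
$$D(z)=\sum_{\rho,\rho'}w_\rho(\hat z_1)\,w_{\rho'}(\hat z_2)\,H\big(\tau(c_{\rho\rho'}),\,\hat z-c_{\rho\rho'}\big).$$

The right side is a fixed continuous function of constantly many network-computable numbers in $[-1,1]$. By the lattice form of the Stone–Weierstrass theorem, it is approximated within $1/4$ by a fixed expression in affine functions, maxima and minima. Adding $\hat z$ gives $\Psi$.

By induction over the gates, all gate values are $O(N)$. So for a large enough $L$ we may clip each public $f_s$ to $[-LN,LN]$ without changing the output. ∎

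Call a function $p:\mathbb R\to[-1,1]$ *admissible* if it is piecewise linear, 1-periodic and $\frac12$-Lipschitz, and is either public or a spike train whose intervals contain no integer. Write $\|u\|=\mathrm{dist}(u,\mathbb Z)$.

**Proposition 7.** There are constants $m$, $W\in\mathbb Z^{m\times m}$ and $c_1>0$, and admissible functions $p_1,\dots,p_m$, such that $t(\varphi)$ can be computed without probes from any $u\in\mathbb R^m$ satisfying
$$\Big\|u_i-\sum_jW_{ij}\,p_j(u_j)\Big\|\le c_1/N\qquad\text{for all }i.\tag{4}$$

*Proof.* Take the network of Lemma 6. Let rows 1 and 2 of a matrix $W'$ be the coefficients of its two outputs. For $s\ge3$, let row $s$ be the coefficients of the argument of gate $s$. Suppose that
$$\Big|\xi_i-\sum_jW'_{ij}f_j(\xi_j)\Big|\le c_0\qquad\text{for all }i,\tag{5}$$
and put $z=(\xi_1,\xi_2)$. By induction on $s$, the number $\xi_s$ is within $O(c_0)$ of the true argument of gate $s$ on input $z$. Rows 1 and 2 then give $|z-\Psi(z)|=O(c_0)$. Fix the constant $c_0\le1$ so that this is at most $1/4$. Then Lemma 5 recovers the sink from $z$.

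It remains to rescale. Let $\Lambda=C_0N$, where the constant $C_0\ge8L$ is so large that the sums in (5) always have absolute value at most $\Lambda/8$. Let $\mathrm{tri}$ be the 1-periodic function equal to $u$ on $[-\frac14,\frac14]$ and to $\frac12-u$ on $[\frac14,\frac34]$. Set
$$p_j(u)=\frac{f_j(\Lambda\,\mathrm{tri}(u))}{2L\Lambda},\qquad W=2LW',\qquad c_1=c_0/C_0.$$
The spike intervals of $f_j$ lie in $(0,\Lambda/4)$, so each $p_j$ is admissible.

Given (4), reduce each $u_i$ modulo 1 into $[-\frac12,\frac12)$. The sum in (4) and the allowed error both have absolute value at most $1/8$. So (4) holds with the ordinary absolute value, and $|u_i|\le1/4$. Therefore $\xi=\Lambda u$ satisfies (5). ∎

## 5. Tolerating two free parameters

Agents from neighbouring instances may take both ends of an instance's cake. This gives the protocol two free parameters. We now make the system hard for every value of these parameters.

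**Proposition 8.** There are constants $R$, $U\in\mathbb Z^{R\times R}$ and $c_2\in(0,1)$, and admissible functions $q_0,\dots,q_{R-1}$, with the following property. The sink can be computed without probes from any $y\in\mathbb R^R$ for which there exist $a,b\in\mathbb R$ with
$$\Big|y_i-a-ib-\sum_jU_{ij}\,q_j(y_j)\Big|\le c_2/N\qquad(0\le i<R).\tag{6}$$

*Proof.* Take $R=3m+6$ and $c_2=\min\{10^{-3},\,c_1/(2R+1)\}$.

The indices $0,\dots,5$ serve as references, and their rows of $U$ are zero. For these indices put $\theta_i=i^2/100$. Let $\sigma_i$ be the continuous 1-periodic function with $\sigma_i(y)=y$ on $[\theta_i+0.0005,\ \theta_i+0.9995]$ that is linear on the gaps. Then $q_i=\sigma_i/2000$ is admissible. Call $i$ *good* if $\|y_i-\theta_i\|\ge0.0005$, and *bad* otherwise. For good $i$ we have $\sigma_i(y_i)\equiv y_i\pmod1$.

At most two references are bad. To see this, let $i<j<k\le5$ and consider
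$$(k-j)y_i-(k-i)y_j+(j-i)y_k.$$
The absolute values of its coefficients sum to at most 10, and it annihilates arithmetic progressions. By (6), its absolute value is at most $0.01$. The same expression in the $\theta$'s equals $(j-i)(k-j)(k-i)/100\in[0.02,0.3]$. If all three indices were bad, the two expressions would agree modulo 1 up to $0.005$, which is impossible.

The remaining indices form three copies of system (4). For $h\in\{0,1,2\}$ and $1\le s\le m$, put $i(h,s)=5+hm+s$ and $q_{i(h,s)}=p_s$. Choose the integer row $i=i(h,s)$ of $U$ so that
$$\sum_jU_{ij}q_j(y_j)=\sum_{s'}W_{ss'}\,p_{s'}(y_{i(h,s')})-(2h+1-i)\,\sigma_{2h}(y_{2h})-(i-2h)\,\sigma_{2h+1}(y_{2h+1}).$$

For some $h$, which we can find from $y$, both $2h$ and $2h+1$ are good. We have the identity
$$a+ib=(2h+1-i)(a+2hb)+(i-2h)\big(a+(2h+1)b\big).$$
So in copy $h$ the two reference terms cancel $a+ib$ modulo 1, with error at most $2Rc_2/N$. Hence $u_s=y_{i(h,s)}$ satisfies (4). ∎

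## 6. Proof of Theorem 1

We use unnormalized lengths and values until Section 6.3.

### 6.1 A group of agents

**Slots.** Put $K=1+2\max|U_{ij}|$, $C=2RK+2$, $g=RC$ and $U_{-1,j}=0$. Divide the *slots* $1,\dots,g$ into $R$ consecutive bins of size $C$, numbered from 0.

The last two slots of bin $i$ are its *sensors*, $s_i=(i+1)C-1$ and $s_i+1$. Among the other slots of bin $i$, give exactly $K+U_{ij}-U_{i-1,j}$ slots *type* $j$, for each $j\in\{0,\dots,R-1\}$. These counts lie in $[1,2K-1]$, so there is room. The remaining slots are *plain*. By telescoping,
$$\#\{k\le s_i:\ k\text{ has type }j\}=(i+1)K+U_{ij}.\tag{7}$$

Arrange all slots in the following cyclic order, and write $k^+$ for the successor of $k$:
$$s_0,\ (\text{type }0\text{ slots}),\ s_0+1,\ \ s_1,\ (\text{type }1\text{ slots}),\ s_1+1,\ \dots,\ s_{R-1}+1,\ (\text{plain slots}).$$

**Gadgets.** Let
$$n_1=100g,\qquad\delta=\frac1{1000g},\qquad\gamma=\frac{\delta}{20g}.$$
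The group's cake is $[0,n_1]$. A *gadget* with origin $o\in\frac12\mathbb Z$ places slot $k$ at $[o+k-1,\,o+k]$. Define
$$\psi_j(x)=\begin{cases}\gamma\,q_j(x/\gamma)&\text{if }|x-o-s_j|\le0.4,\\ 0&\text{if }|x-o-s_j|\ge0.45,\end{cases}$$
and interpolate linearly in between.

The gadget has one agent $k$ for each slot $k$. Her valuation starts from density 1 on $[0,n_1]$ and is modified as follows.

- She has one extra unit of density on the central interval of length $\delta$ in slot $k$, and likewise in slot $k^+$.
- If $k=s_j$, add $\psi_j$ to her cumulative function.
- If $k^+=s_j+1$, subtract $\psi_j$ from her cumulative function.

**Groups.** A *group* has $n_1$ agents. They are the agents of two gadgets, with origins $2$ and $g+4.5$, and $n_1-2g$ agents of constant density 1. Both gadgets use the same $\varphi$.

All densities are piecewise constant and lie in $[\frac12,2]$. Every agent values every interval within $3\delta$ of its length. Since $1/\gamma$ is a multiple of 10, the numbers $(o+s_j\pm0.4)/\gamma$ are integers. So each $\psi_j$ is public or a spike train. All total values are public and at most $2n_1$.

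### 6.2 Decoding an allocation

**Lemma 9.** Let $\eta\le c_2\gamma/(g^2N)$ and $0\le\xi_0\le\dots\le\xi_{n_1}\le n_1$. Suppose the intervals $[\xi_{k-1},\xi_k]$ are assigned bijectively to the group's agents. Suppose also that no agent prefers any of these intervals, or either leftover $[0,\xi_0]$ or $[\xi_{n_1},n_1]$, to her own piece by more than $\eta$. Then $t(\varphi)$ can be computed from the $\xi_k$ without probes.

*Proof.* Note that $\eta\le\gamma\le\delta$.

*Step 1: one gadget is aligned with the cuts.* Let $\ell\le1$ be the smallest length of an assigned piece. The envy condition for its owner shows that every piece and both leftovers have length at most $\ell+7\delta$. Hence $n_1\le(n_1+2)(\ell+7\delta)$, and every assigned length is within $2/n_1+7\delta=0.027/g$ of 1. It follows that $\xi_0\le1.01$ and
$$|\xi_k-\xi_0-k|\le0.1\qquad(0\le k\le3g).$$

The number $\xi_0$ is within $1/4$ of $\mathbb Z$ or of $\mathbb Z+\frac12$. So for one of the two origins $o$ there is an integer $k_0\in[0,g+5]$ with $|\xi_0+k_0-o|\le1/4$. We work with this gadget from now on.

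Put $x_k=\xi_{k_0+k}$ for $0\le k\le g$, and $I_k=[x_{k-1},x_k]$ for $1\le k\le g$. Then
$$|x_k-o-k|\le0.35.\tag{8}$$
Thus $I_k$ contains the central interval of slot $k$, and it does not meet the other gadget's slots.

*Step 2: gadget agent $k$ holds $I_k$ or $I_{k^+}$.* Call these two pieces her *favourites*. She values an assigned piece $I$ at
$$|I|+\delta\,\mathbf 1[I\text{ is a favourite}],$$
up to an error of $2\gamma$. An agent outside this gadget values each $I_k$ at exactly $|I_k|$, and every piece $I$ at no less than $|I|-2\gamma$.

Suppose some gadget agent holds no favourite. Reassign $I_k$ to agent $k$ for every $k$, and give the displaced outside agents the vacated pieces. This permutes the pieces of at most $2g$ agents. Their total length is unchanged, so their total value increases by at least $\delta-8g\gamma=12g\gamma$. But the envy condition bounds the increase by $2g\eta\le2g\gamma$, a contradiction.

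If agent $k$ holds $I_{k^+}$, then agent $k^+$ must hold $I_{k^{++}}$, and so on around the cycle. Hence either every agent $k$ holds $I_k$, or every agent $k$ holds $I_{k^+}$.

*Step 3: prices are nearly equal.* Define
$$\mathrm{pr}(k)=\begin{cases}|I_k|-\psi_j(x_{s_j})&\text{if }k\text{ has type }j,\\ |I_k|&\text{if }k\text{ is a sensor or is plain}.\end{cases}$$
By (8), $\psi_j(x_k)=0$ unless $k=s_j$. We claim that every gadget agent $k$ satisfies
$$V_k(I_{k^+})-V_k(I_k)=\mathrm{pr}(k^+)-\mathrm{pr}(k).\tag{9}$$
The two bonuses of size $\delta$ cancel, and there are three cases.

- If $k=s_j$, her value for $I_k$ has the extra term $\psi_j(x_{s_j})$, and $k^+$ has type $j$.
- If $k^+=s_j+1$, her value for $I_{k^+}$ has the same extra term, and $k$ has type $j$.
- Otherwise there is no extra term, and $k$ and $k^+$ either have the same type or both have no type.

In each case (9) holds.

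By Step 2, the increments in (9) are either all at most $\eta$ or all at least $-\eta$. Going around the cycle from any slot to any other and back shows that any two prices differ by at most $g\eta$.

*Step 4: the sensor cuts solve (6).* Put $\lambda=\mathrm{pr}(1)$. Sum the lengths of $I_1,\dots,I_{s_i}$ and use (7). This gives
$$\Big|x_{s_i}-x_0-s_i\lambda-\sum_j\big((i+1)K+U_{ij}\big)\psi_j(x_{s_j})\Big|\le g^2\eta.$$
Let $y_i=x_{s_i}/\gamma$. By (8), $\psi_j(x_{s_j})=\gamma q_j(y_j)$. Dividing by $\gamma$ and using $s_i=(i+1)C-1$ yields (6), with
$$b=\frac{C\lambda}\gamma+K\sum_jq_j(y_j),\qquad a=b+\frac{x_0-\lambda}\gamma.$$
Proposition 8 now recovers the sink from $y$. ∎

### 6.3 Many groups

Let $n\ge n_1$ and $G=\lfloor n/n_1\rfloor$. Build $G$ groups from $\varphi_1,\dots,\varphi_G$ and place their cakes side by side. Give each remaining agent a separate unit interval on which her density is 1. Call these cakes and intervals *regions*. Each agent has density zero outside her own region. Finally, rescale the whole cake to $[0,1]$ and normalize each valuation.

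Consider a connected ε-envy-free allocation with $\varepsilon<1/(n_1+2)$. We first show that every agent gets positive value.

Suppose exactly $B$ regions have an agent who gets value zero. Such an agent values every piece at most $\varepsilon$. So her region meets at least $1/\varepsilon$ pieces in positive length, and it wholly contains at least $1/\varepsilon-2>n_1$ of them. The owner of a contained piece either belongs to that region or gets value zero. In both cases she belongs to one of the $B$ regions. If $B>0$, this gives more than $Bn_1$ pieces with at most $Bn_1$ owners, which is impossible.

Thus every piece meets its owner's region in positive length. Since pieces are intervals, outsiders can take only a prefix and a suffix of a group's region. The allocation therefore induces on each group the situation of Lemma 9, with $\eta=2n_1\varepsilon$.

Put $c_3=c_2\gamma/(2n_1g^2)$ and $M=\lfloor\sqrt{c_3/\varepsilon}\rfloor$. For $\varepsilon$ below an absolute constant, we have $M\ge25$ and $c_3/(4\varepsilon)\le N\le c_3/\varepsilon$. Lemma 9 then recovers all $G$ sinks. By Lemma 4, the cost of any protocol is at least
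$$\frac{GN}{800}\ \ge\ \frac{c_3}{6400\,n_1}\cdot\frac n\varepsilon.$$
This proves Theorem 1. ∎

**Remark.** Zero densities are not needed. Replace each $F_i(x)$ by $(1-\varepsilon)F_i(x)+\varepsilon x$. This preserves condition 1 of Lemma 4, and an ε-envy-free allocation for the new instance is $4\varepsilon$-envy-free for the old one.

## 7. Proof of Theorem 2

Here Proposition 7 applies directly. Put $\omega=\max\{1,\max|W_{ij}|\}$ and redefine $\gamma=1/(10\,\omega(m+1)^2)$.

A group now has agents $0,\dots,m$ and region $[0,m+1]$, divided into blocks $B_j=[j,j+1]$. For $1\le i,j\le m$ define
$$\psi_{ij}(x)=\begin{cases}-(-1)^{i+j}\,\gamma\,W_{ij}\,p_j(x/\gamma)&\text{if }|x-j-\frac12|\le0.4,\\ 0&\text{if }|x-j-\frac12|\ge0.45,\end{cases}$$
and interpolate linearly in between. Let $\mu_i$ be the signed measure with cumulative function $|[0,x]\cap B_i|+\sum_j\psi_{ij}(x)$. Its density has absolute value at most $2\omega$.

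Agent 0 has Lebesgue measure on the region. Agent $i\ge1$ has Lebesgue measure plus $\mu_i/(4\omega)$. These measures are positive, have public total mass at most $m+2$, and satisfy condition 1 of Lemma 4.

As in Section 6.3, place $G=\lfloor n/(m+1)\rfloor$ groups side by side, give each remaining agent a private interval, and normalize.

Let $\chi$ be an ε-consensus halving, and put $\eta=8\omega(m+2)\varepsilon$. Assume $\eta\le0.2/(m+1)$. In each group's coordinates,
$$\Big|\int_0^{m+1}\chi\,dx\Big|\le\eta,\qquad\Big|\int\chi\,d\mu_i\Big|\le\eta\quad(1\le i\le m).\tag{10}$$

Suppose $\chi$ has at most $m+1$ sign changes in the interior of this region. The functions $\psi_{ij}$ then contribute at most $2(m+1)\gamma\omega=0.2/(m+1)$ in absolute value to $\int\chi\,d\mu_i$. By (10),
$$\Big|\int_{B_i}\chi\,dx\Big|\le\frac{0.4}{m+1}\quad(i\ge1),\qquad\Big|\int_{B_0}\chi\,dx\Big|\le0.4.$$
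So the interior of each block $B_j$ contains exactly one sign change $x_j$, and $|x_j-j-\frac12|\le0.2$.

It follows that every group uses at least $m+1$ sign changes. Each remaining agent uses at least one. Only $n$ are available, so every group uses exactly $m+1$, and the preceding description applies to all groups.

Fix a group. Negating $\chi$ if necessary, assume $\chi=(-1)^j$ immediately to the left of $x_j$. Put $u_j=(x_j-j-\frac12)/\gamma$. Since $(j+\frac12)/\gamma$ is an integer,
$$\int\chi\,d\mu_i=2(-1)^i\gamma u_i+\sum_j2(-1)^j\psi_{ij}(x_j)=2(-1)^i\gamma\Big(u_i-\sum_jW_{ij}\,p_j(u_j)\Big).$$

By (10), $u$ satisfies (4) whenever $\eta\le2\gamma c_1/N$. For small $\varepsilon$ we can meet this condition with $N=M^2=\Theta(1/\varepsilon)$. Proposition 7 then recovers every sink, and Lemma 4 gives cost at least $GN/800=\Omega(n/\varepsilon)$. For fixed $n$ this matches the $O(n^2/\varepsilon)$ upper bound of [3]. ∎
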